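\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Heis}{Heis}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
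\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\tL}{\widetilde L}

\title[Endo-factors and depth zero]{Endo-factors, depth zero, and beta extensions with full intertwining}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth representations of $p$-adic general linear and classical groups and their inner forms, with $p$ odd for classical groups, over an arbitrary $\ZZ[1/p,\mu_{p^\infty}]$-algebra. We prove that every endo-factor is equivalent to the depth zero category of the corresponding centralizer. There is no tameness hypothesis, and the equivalence is compatible with parabolic induction and restriction. It follows that the generation of an endo-factor by $m$-realizations, due to Helm, Kurinczuk, Skodlerack and Stevens, is the last step of a finite resolution. We also prove their conjecture that there is a family of beta extensions with full intertwining.
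\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the work of Bushnell--Kutzko \cite{BK93}, it has been expected that the representations of a $p$-adic group with a fixed wild part behave like the depth zero representations of a smaller group. For classical groups and inner forms, the wild part is described by the semisimple characters of Stevens \cite{St05} and Skodlerack \cite{Sk1,Sk2}. Their intertwining classes are the endo-parameters of Kurinczuk--Skodlerack--Stevens \cite{KSS}. To each endo-parameter, Helm--Kurinczuk--Skodlerack--Stevens attach a category of representations, its \emph{endo-factor}. They prove in \cite[Theorem 1.1]{HKSS} that its objects are generated by \emph{$m$-realizations}, the semisimple characters attached to vertices in the building of a centralizer. In \cite{HKSS2} they show that the endo-factors decompose the category of all smooth representations.

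Here we determine these categories up to equivalence. The group $G$ is any of those considered in \cite{HKSS}: an inner form of a general linear group, in any residual characteristic $p$, or of a symplectic, special orthogonal or unitary group, with $p$ odd. The base field may have any characteristic. We put $R_0=\ZZ[1/p,\mu_{p^\infty}]$ and let $R$ be any commutative $R_0$-algebra.

\subsection{Reduction to depth zero}
Let $\ft$ be an endo-parameter for $G$, realized by a semisimple character attached to an element $\beta$, and let $L=G_\beta$ be the centralizer of $\beta$. To a point $x$ of the enlarged building $\cB$ of $L$ are attached its stabilizer $L_x$, the pro-$p$ radical $L_x^+$, compact open subgroups $H^1_x\subseteq J^1_x\subseteq J_x=L_xJ^1_x$ of $G$, a realization $\theta_x$ of $\ft$ on $H^1_x$, and a Heisenberg representation $\eta_x$ of $J^1_x$.

\begin{theorem}[see Theorem \ref{thm:equiv}]\label{A}
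There is an $R$-linear equivalence
\[\Phi:\Rep_R(\ft)\xrightarrow{\ \sim\ }\Rep_R(L)_0\]
between the endo-factor of $\ft$ and the category of depth zero representations of $L$. There are extensions $\kappa_x$ of $\eta_x$ to $J_x$ such that $\Phi(\ind_{J_x}^G(\kappa_x\otimes\rho))\simeq\ind_{L_x}^L\rho$ for every $R[L_x/L_x^+]$-module $\rho$. The resulting isomorphisms of Hecke algebras preserve supports.
\end{theorem}

In particular, every Bernstein block and every $\ell$-block of $G$ is equivalent to a depth zero block of some $G_\beta$. This is the reduction to depth zero predicted in \cite[\S1.3]{HKSS2}.

For inner forms of general linear groups such a reduction is due to Chinello \cite{Chinello}. For tame types over $\mathbb C$, Hecke algebra isomorphisms were obtained by Adler--Fintzen--Mishra--Ohara \cite{AFMO}. The closest result is that of Dat--Fintzen \cite{DF}. They treat general tamely ramified groups over $\ZZ[\mu_{4p^\infty},1/\sqrt p]$, and reach all blocks when $p$ does not divide the order of the Weyl group. They ask whether their strategy can be carried out for the semisimple characters of classical groups. Theorem \ref{A} does this for every odd $p$, including when $F[\beta]$ is wildly ramified or inseparable over the base field $F$, and over the smaller ring $R_0$.

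\subsection{Resolutions by $m$-realizations}
The building $\cB$ has an $L$-invariant tiling whose tiles have compact stabilizers; see \S\ref{ss:res}. We index the objects above by a tile $c$ by taking $x$ to be its barycentre.

\begin{theorem}[see Theorem \ref{thm:res}]\label{B}
Every $\pi$ in $\Rep_R(\ft)$ has a functorial resolution
\[0\to C_n(\pi)\to\dots\to C_0(\pi)\to\pi\to0,\qquad C_q(\pi)=\bigoplus_{c}\ind_{J_c}^G(\pi^{\theta_c}\otimes\mathrm{or}_c).\]
Here $n=\dim\cB$, the sum is over the finitely many $L$-orbits of $q$-dimensional tiles, $\pi^{\theta_c}$ is the $\theta_c$-isotypic component, and $\mathrm{or}_c$ is the orientation character.
\end{theorem}

The characters occurring in $C_0(\pi)$ are $m$-realizations, so the surjectivity of the last map is \cite[Theorem 1.1]{HKSS}. For the trivial endo-parameter the resolution is essentially that of Schneider--Stuhler \cite{SS}. Related complexes for simple types of general linear groups were studied by Broussous--Schneider \cite{BS} and Navarro \cite{Navarro}.

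\subsection{Beta extensions with full intertwining}
\begin{theorem}[see Theorem \ref{thm:beta}]\label{C}
Let $R$ be an algebraically closed field. If $x$ is a vertex then $\kappa_x$ is a beta extension, and for all $x,y\in\cB$ every element of $G_\beta$ intertwines $\kappa_x$ with $\kappa_y$.
\end{theorem}

This proves \cite[Conjecture 6.8]{HKSS}, and so gives compatible families of beta extensions by \cite[Proposition 6.7]{HKSS}. Skodlerack--Ye \cite{SY} construct compatible families for general linear groups. In the classical case they obtain compatibility on the subgroups $J_x^\circ\subseteq J_x$ attached to parahoric subgroups. In the tame case full intertwining is due to Fintzen--Kaletha--Spice \cite{FKS}.

\subsection{Parabolic induction and restriction}
Let $M$ be a Levi subgroup of $G$ which stabilizes a $\beta$-stable decomposition of the underlying space, and let $P=MU$ be a parabolic subgroup. The characters $\theta_x$ restrict to give an endo-parameter $\ft_M$ for $M$. We extend the equivalences by zero on the other endo-factors, and use unnormalized parabolic functors.

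\begin{theorem}[see Theorem \ref{thm:par}]\label{D}
There is an equivalence $\Phi_M:\Rep_R(\ft_M)\to\Rep_R(M\cap L)_0$ such that
\[\Phi_M(\pi_U)\simeq\Phi(\pi)_{U\cap L}\qquad\text{and}\qquad\Phi(i_P^G\tau)\simeq i_{P\cap L}^L\Phi_M(\tau),\]
naturally in $\pi\in\Rep_R(G)$ and $\tau\in\Rep_R(\ft_M)$.
\end{theorem}

In the tame setting, compatibility of the equivalences with parabolic induction is left for future work in \cite{DF}.

\subsection{Structure of the paper}
Section \ref{s:prelim} lists the results on semisimple characters that we quote, and Section \ref{s:build} describes how the groups $H^1_x$ and $J^1_x$ vary with $x$. In Section \ref{s:heis} we glue the $\eta_x$ over the building. The obstruction to letting $L$ act on the glued family is a central extension of $L$, and the main point, in Section \ref{s:split}, is that it splits. Modulo $p$-power roots of unity, we identify it with the metaplectic extension attached to the symplectic space $\operatorname{Lie}(G)/\operatorname{Lie}(L)$. This is split in Appendix \ref{app} using Kudla's formulas \cite{Kudla}. The $p$-primary part is removed by a transfer argument. Thus we never compute the sign characters which appear in the work of Blondel \cite{Blondel} and in \cite{FKS,SY}. Sections \ref{s:equiv} and \ref{s:par} prove the four theorems. The idea of obtaining an equivalence from a coefficient system of Heisenberg representations is taken from Dat \cite{Dat18} and Dat--Fintzen \cite{DF}.

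\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We follow \cite[\S\S2--3]{HKSS}. Thus $F/F_\circ$ is an extension of local fields of degree at most two, $D$ is a central division algebra over $F$, and $A=\End_D(V)$ for a right $D$-vector space $V$. Either $h=0$, $F=F_\circ$ and $G=A^\times$; or $p$ is odd, $h$ is a non-degenerate $\varepsilon$-hermitian form on $V$, and $G$ is the group of points of the identity component of its isometry group. The group $\Sigma$ of order two acts on $A^\times$ and on $A$, trivially if $h=0$. Its fixed points are the isometry group and the Lie algebra $\fg$ of $G$. We fix a Galois-invariant character $\psi$ of $F$ of conductor $\mathfrak p_F$.

Put $\mu=\mu_{p^\infty}\subset R_0^\times$. For a smooth character $\chi$ of a pro-$p$ group $K$ we write $e(K,\chi)$ for the projector onto the $\chi$-isotypic part, and $e(K)=e(K,1)$.

We fix $\ft$, a realization $\theta$ of $\ft$, and a self-dual element $\beta\in A$ underlying $\theta$. Put $E=F[\beta]=\bigoplus_{i\in I}E_i$, with the $E_i$ fields, and let $V=\bigoplus V_i$ be the associated splitting. Let $B$ be the centralizer of $\beta$ in $A$, and $L=B\cap G$.

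\subsection{The centralizer and its depth zero representations}\label{ss:L}
The group $L$ is a product of groups $L_i$, one for each $\Sigma$-orbit in $I$. We call $L_i$ \emph{linear} if $h=0$ or the orbit has two elements; it is then an inner form of a general linear group over $E_i$. The other factors are unitary groups, apart from at most one, on which $\beta$ vanishes. A finite extension of $F_\circ$ is isomorphic as a local field to its maximal separable subextension. Hence $L$ may be regarded as the group of points of a connected reductive $F_\circ$-group.

We identify the enlarged building $\cB$ of $L$ with the set of self-dual $\fo_E$-$\fo_D$-lattice functions $\Lambda_x$ in $V$, as in \cite[\S4]{HKSS}. The corresponding filtration of $A$ is written $\fa_{x,s}\supseteq\fa_{x,s+}$, for $s\in\mathbb R$, with $\mathfrak p_F\fa_{x,s}=\fa_{x,s+1}$. Then $L_x^+=L\cap(1+\fa_{x,0+})$, and we put $L^+=\bigcup_xL_x^+$. Facets are taken for the strong structure, so $x$ and $y$ lie in the same facet exactly when $L_x^+=L_y^+$. Each parahoric subgroup has an open Sylow pro-$p$ subgroup of the form $L_y^+$.

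The subgroup $L^0$ generated by the parahoric subgroups is the kernel of the Kottwitz homomorphism \cite{HR}. Hence $L/L^0=\prod\Omega_i$ with $\Omega_i$ cyclic. The group $\Omega_i$ is infinite if $L_i$ is linear or is $\mathrm{SO}(1,1)$, and has order at most two otherwise. A closed chamber is a strict fundamental domain for $L^0$ in the reduced building. So $L^0$ is the amalgam of the parahoric subgroups containing a given Iwahori subgroup \cite[II.12]{BH}.

The representations of $L$ generated by their $L_x^+$-fixed vectors form a direct factor $\Rep_R(L)_0$ of $\Rep_R(L)$ \cite[Appendice]{Dat09}. An $L$-equivariant coefficient system $(\cV_\sigma)$ on the facets has \emph{depth zero} if $L_\sigma^+$ acts trivially on $\cV_\sigma$ and, whenever $\sigma\subseteq\overline{\sigma'}$, the transition map identifies $\cV_{\sigma'}$ with the $L_{\sigma'}^+$-invariants of $\cV_\sigma$.

\begin{theorem}[{Meyer--Solleveld \cite[Theorem 2.4]{MS}, Lanard \cite{Lanard}}]\label{thm:Lanard}
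The functor $\rho\mapsto(\rho^{L_\sigma^+})_\sigma$ is an equivalence from $\Rep_R(L)_0$ to the category of equivariant coefficient systems of depth zero. The chain complex of this system on the reduced building is a resolution of $\rho$.
\end{theorem}

\subsection{Semisimple characters}
The rational points of $\cB$ correspond to lattice sequences. For such a point $x$, let $\fH_x\subseteq\fJ_x\subseteq\fa_{x,0+}$ be the lattices usually written $\fH^1(\beta,\Lambda_x)$ and $\fJ^1(\beta,\Lambda_x)$. Then $H^1_x=G\cap(1+\fH_x)$ and $J^1_x=G\cap(1+\fJ_x)$. Let $\theta_x:H^1_x\to\mu$ be the transfer of $\theta$, and put $e_x=e(H^1_x,\theta_x)$. We use the following known facts.

\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item\label{S1} (\cite[\S3]{St05}, \cite[\S\S6, 9]{SkSt}, \cite[\S\S4--5]{Sk1}.) The lattices are $\Sigma$-stable and $\fJ_x\fJ_x\subseteq\fH_x$. They are given by
\begin{equation}\label{eq:HJ}
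\fH_x=\sum_{j=0}^k B_j\cap\fa_{x,(r_j/2)+},\qquad \fJ_x=\fH_x+\sum_{j=1}^kB_j\cap\fa_{x,r_j/2},
\end{equation}
where $B_j$ is the centralizer of $\gamma_j$, for any \emph{defining sequence} $\beta=\gamma_0,\dots,\gamma_k=0$ at $x$. This means that each $\gamma_j$ is semisimple, $\Lambda_x$ is an $\fo_{F[\gamma_j]}$-lattice function, $\gamma_{j+1}$ commutes with the idempotents of $F[\gamma_j]$, and $\gamma_j-\gamma_{j+1}\in\fa_{x,-r_{j+1}}$. Here $-r_{j+1}$ is the critical exponent of $\gamma_j$ divided by the $F$-period, and $0=r_0<r_1<\dots<r_k$. The number $r_{j+1}$ depends only on the minimal polynomial of $\gamma_j$ \cite[\S8.1]{KSS}. Defining sequences exist for any $\fo_E$-$\fo_D$-lattice sequence, and may be chosen to commute with the idempotents of $E$.

\item\label{S2} (\cite[\S3]{St08}, \cite[\S6]{Sk1}, \cite[\S6]{Sk2}.) The group $J^1_x$ normalizes $\theta_x$. Conjugation by $b\in L$ carries $(J^1_x,H^1_x,\theta_x)$ to $(J^1_{bx},H^1_{bx},\theta_{bx})$. The characters $\theta_x$ and $\theta_y$ agree on $H^1_x\cap H^1_y$.

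\item\label{S3} Put $\omega(X,Y)=\trd(\beta(XY-YX))$. An element $X\in A$ satisfies $\psi(\omega(X,\fH_x))=1$ if and only if $X\in\fJ_x+B$. For $1+X,1+Y\in J^1_x$ we have $\theta_x([1+X,1+Y])=\psi(\omega(X,Y))$.

The first assertion is the exact sequence of \cite[Lemma 3.17]{St05}. For the second, \cite[Lemma 3.23]{St05} gives the value $\psi(\omega(X,Y(1+X)^{-1}))$, which is the same because $\fJ_x\fJ_x\subseteq\fH_x$. For $D\neq F$ see the proofs of \cite[Lemma B.4, Proposition B.9]{HKSS}.

\item\label{S4} (\cite[\S\S3--4]{KS}, \cite[\S\S4, 6]{Sk2}, recalled in the proof of \cite[Lemma 6.10]{HKSS}.) The set of elements of $G$ intertwining $\theta_x$ with $\theta_y$ is $J^1_yLJ^1_x$. For $b\in L$ we have $J^1_ybJ^1_x\cap L=L_y^+bL_x^+$.

\item\label{S5} (\cite[\S5]{St08}, \cite[\S8]{Sk3}.) A \emph{$\beta$-Levi subgroup} $M$ is the stabilizer in $G$ of a decomposition of $V$ into $E\otimes_FD$-submodules, self-dual if $h\ne0$. Let $P=MU$ and $\bar P=M\bar U$ be opposite parabolic subgroups. The lattice functions split by the decomposition form the building $\cB_M\subseteq\cB$ of $M\cap L$. For $x\in\cB_M$, the groups $L_x^+$, $H^1_x$ and $J^1_x$ have Iwahori decompositions, and $\theta_x$ is trivial on $H^1_x\cap U$ and $H^1_x\cap\bar U$. The restrictions $\theta_x|_{H^1_x\cap M}$ are tensor products of semisimple characters of the factors of $M$, related by transfer. We write $\ft_M$ for their endo-parameter.

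\item\label{S6} Every realization of $\ft$ is $G$-conjugate to some $\theta_x$ (\cite[Proposition 4.14]{HKSS} and its proof). The representations generated by the isotypic components of these characters form a direct factor $\Rep_R(\ft)$ of $\Rep_R(G)$, and $i_P^G$ maps $\Rep_R(\ft_M)$ into it \cite[Theorem 1.1]{HKSS2}.
\end{enumerate}

\section{Semisimple characters along the building}\label{s:build}

\subsection{Cells}
\begin{lemma}\label{lem:apt}
There are rational numbers $0=r_0<\dots<r_k$ with the following property. Let $V=\bigoplus_aV^a$ be a decomposition into simple $E\otimes_FD$-modules. Then there are subalgebras $B=B_0,\dots,B_k=A$, containing the projections onto the $V^a$, such that \eqref{eq:HJ} holds for every rational $x\in\cB$ split by the decomposition.
\end{lemma}

\begin{proof}
For each $i$ fix a simple $E_i\otimes_FD$-module $S_i$ and a rational $\fo_{E_i}$-$\fo_D$-lattice function in it. Fix a defining sequence $(\gamma_j)$ for $\beta$ on $\bigoplus S_i$ which lies in $\prod\End_D(S_i)$. Identify each $V^a$ with one of the $S_i$ and let $\gamma_j$ act diagonally on $V$. The lattice functions in $S_i$ are all translates of one another. So, if $x$ is split by the decomposition, $\Lambda_x$ is an $\fo_{F[\gamma_j]}$-lattice function and $\gamma_j-\gamma_{j+1}\in\fa_{x,-r_{j+1}}$. The minimal polynomials are unchanged, so $(\gamma_j)$ is a defining sequence at $x$.
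\end{proof}

Any two points $x,y\in\cB$ are split by one such decomposition. As $z$ moves along the segment $[x,y]$, the filtration induced by $z$ on $\Hom_D(V^a,V^b)$ is shifted by an affine function of $z$.

Fix $N\geq1$ with $Nr_j\in2\ZZ$ for all $j$. We write $x\preceq y$ if
\[\fa_{x,s+}\subseteq\fa_{y,s+}\subseteq\fa_{y,s}\subseteq\fa_{x,s}\qquad\text{for all }s\in\tfrac1N\ZZ.\]
This is an $L$-invariant preorder, and we call its equivalence classes \emph{cells}. In an apartment, the cells are the faces of a locally finite arrangement of rational hyperplanes, and $x\preceq y$ means that $x$ lies in the closure of the cell of $y$. Thus every cell contains a rational point. A segment meets finitely many cells, and consecutive ones are comparable. The facets of $\cB$, and the subsets $\cB_M$, are unions of cells.

The set $\St(x)=\{y:x\preceq y\}$ is open. It is convex, because for $z\in[y,y']$ we have $\fa_{y,s+}\cap\fa_{y',s+}\subseteq\fa_{z,s+}$ and $\fa_{z,s}\subseteq\fa_{y,s}+\fa_{y',s}$.

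\begin{lemma}\label{lem:nerve}
If $C\subseteq\cB$ is a non-empty convex union of cells, the poset of cells of $C$ has contractible nerve.
\end{lemma}

\begin{proof}
Give the poset the topology whose basic open sets are the sets of elements above a given one. Their inverse images in $C$ are the convex open sets $C\cap\St(x)$. By \cite[Theorems 2 and 6]{McCord}, both $C$ and the nerve are weakly equivalent to the poset.
\end{proof}

By Lemma \ref{lem:apt} and \ref{S2}, the objects $\fH_x$, $\fJ_x$ and $\theta_x$ depend only on the cell of $x$. We use this to define them for all $x\in\cB$. Lemma \ref{lem:apt} and \ref{S2}--\ref{S5} remain valid.

\subsection{The symplectic space}
The form $\omega$ makes $W=\fg/(\fg\cap B)$ a symplectic space over $F_\circ$, on which $L$ acts. Let $\cH_x\subseteq\cJ_x$ be the images in $W$ of $\fH_x\cap\fg$ and $\fJ_x\cap\fg$, and put $W_x=\cJ_x/\cH_x$. If $h\neq0$, the two eigenspaces of $\Sigma$ in $A$ are orthogonal for $\psi\circ\omega$. So \ref{S3} gives, in all cases, $\cJ_x=\cH_x^\perp$ with respect to $\psi\circ\omega$.

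The map $1+X\mapsto X$ is a $\Sigma$-equivariant isomorphism $(1+\fJ_x)/(1+\fH_x)\to\fJ_x/\fH_x$, and $\fJ_x\cap B=\fH_x\cap B$. Taking fixed points gives
\[J^1_x/H^1_x\simeq W_x.\]
Under this isomorphism the commutator pairing of $\theta_x$ is $\psi\circ\omega$.

\begin{proposition}\label{prop:var}
\begin{enumerate}[(i)]
\item Suppose $x\preceq y$. Then $L_x^+\subseteq L_y^+\subseteq L_x$, $H^1_x\subseteq H^1_y$, and
\[H^1_y=L_y^+(H^1_y\cap J^1_x),\qquad J^1_y=L_y^+(J^1_y\cap J^1_x).\]
Moreover $\cH_x\subseteq\cH_y\subseteq\cJ_y\subseteq\cJ_x$, and $J^1_x\cap J^1_y$ is the inverse image of $\cJ_y/\cH_x$ in $J^1_x$.
\item Suppose $z\in[x,y]$, and let $K$ stand for one of $L^+$, $H^1$, $J^1$. Then
\[K_x\cap K_y\subseteq K_z=(K_z\cap K_y)(K_z\cap K_x).\]
Consequently $e_ye_ze_x=e_ye_x$ and $e(L_y^+)e(L_z^+)e(L_x^+)=e(L_y^+)e(L_x^+)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first pass from lattices to groups. Suppose $\mathfrak Z=\mathfrak X+\mathfrak Y$, where all three are $\Sigma$-stable compact subrings of some $\fa_{w,0+}$ and $\mathfrak Y$ is open in $\mathfrak Z$. Additive Haar measure on $\mathfrak Z$ is invariant under multiplication by $1+\mathfrak Z$, so indices in $1+\mathfrak Z$ can be computed additively, and likewise for $\mathfrak X$. From $(\mathfrak X:\mathfrak X\cap\mathfrak Y)=(\mathfrak Z:\mathfrak Y)$ we get $1+\mathfrak Z=(1+\mathfrak X)(1+\mathfrak Y)$. This factorization survives intersection with $G$, since for $p$ odd $\Sigma$ has trivial first cohomology in a pro-$p$ group.

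(i) Apply Lemma \ref{lem:apt} to a decomposition splitting $x$ and $y$. Comparing terms in \eqref{eq:HJ} gives $\fH_x\subseteq\fH_y$ and
\[\fH_y=(B\cap\fa_{y,0+})+(\fH_y\cap\fJ_x),\qquad\fJ_y=(B\cap\fa_{y,0+})+(\fJ_y\cap\fJ_x).\]
In particular $\fJ_x\cap\fJ_y$ contains $\fH_x$ and has the same image in $A/B$ as $\fJ_y$. All the assertions follow.

(ii) The lattice defining $K_z$ is the direct sum of its intersections with the spaces $\Hom_D(V^a,V^b)$. By \eqref{eq:HJ} each of these varies monotonically along $[x,y]$, so it lies between its values at the two endpoints. This gives the inclusion and the factorization. By \ref{S2}, we can then write $e_z=e(H^1_z\cap H^1_y,\theta_y)\,e(H^1_z\cap H^1_x,\theta_x)$, and the two factors are absorbed by $e_y$ and $e_x$. The same argument applies to $L^+$.
\end{proof}

\section{Heisenberg systems}\label{s:heis}

\subsection{Models}
Let $\Gamma$ be a central extension of a finite abelian $p$-group by $\mu$, with non-degenerate commutator pairing. A \emph{Heisenberg module} for $\Gamma$ is an $R_0[\Gamma]$-module $\eta$ isomorphic to $\ind_\Delta^\Gamma\chi$, where $\Delta$ is a maximal abelian subgroup and $\chi:\Delta\to\mu$ extends the identity of $\mu$.

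The group $\Gamma/\Delta$ permutes the conjugates of $\chi$ simply transitively, and $p$ is invertible. So $\End_{R_0}(\eta)$ is the twisted group algebra of $\Gamma/\mu$. Hence
\begin{equation}\label{eq:Morita}
\eta\otimes_{R_0}\Hom_\Gamma(\eta,\mathcal X)\xrightarrow{\ \sim\ }\mathcal X
\end{equation}
for every module $\mathcal X$ on which $\mu$ acts through $\mu\subset R_0^\times$. By Mackey's formula the homomorphisms between two Heisenberg modules form a free $R_0$-module, necessarily of rank one. So any two are isomorphic, by an isomorphism unique up to $R_0^\times$.

\begin{definition}
A \emph{Heisenberg system} consists of the following data, indexed by cells.
\begin{enumerate}[(i)]
\item Central extensions $\Gamma_x$ of $W_x$ by $\mu$, with commutator pairing $\psi\circ\omega$.
\item For $x\preceq y$, a homomorphism $\mathrm p_{xy}:\Gamma_{xy}\to\Gamma_y$, where $\Gamma_{xy}\subseteq\Gamma_x$ is the inverse image of $\cJ_y/\cH_x$. It is the identity on $\mu$ and lifts the projection to $W_y$. For $x\preceq y\preceq z$ we require $\mathrm p_{xz}=\mathrm p_{yz}\mathrm p_{xy}$ on $\Gamma_{xz}$.
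\item An action of $L$ by isomorphisms $\Gamma_x\to\Gamma_{gx}$ which are the identity on $\mu$, lift the action on $W$, and commute with the maps $\mathrm p_{xy}$.
\end{enumerate}
\end{definition}

The kernel $K_{xy}$ of $\mathrm p_{xy}$ maps isomorphically onto $\cH_y/\cH_x$, and its normalizer is $\Gamma_{xy}$. Let $\eta$ be a Heisenberg module for $\Gamma_x$. We may take $\Delta\supseteq K_{xy}$ and $\chi$ trivial on $K_{xy}$. This shows that $\eta^{K_{xy}}$ is a Heisenberg module for $\Gamma_y$, and that
\begin{equation}\label{eq:ind}
\eta\simeq\ind_{\Gamma_{xy}}^{\Gamma_x}\eta^{K_{xy}}.
\end{equation}

A \emph{model} of the system is a family of Heisenberg modules $\eta_x$ for the $\Gamma_x$, together with $\Gamma_{xy}$-isomorphisms $\iota_{xy}:\eta_y\to\eta_x^{K_{xy}}$ for $x\preceq y$, such that $\iota_{xy}\iota_{yz}=\iota_{xz}$.

\begin{lemma}\label{lem:model}
A Heisenberg system has a model. It is unique up to isomorphism, and its automorphism group is $R_0^\times$.
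\end{lemma}

\begin{proof}
Choose the $\eta_x$ and $\iota_{xy}$ arbitrarily. The maps $\iota_{xy}\iota_{yz}$ and $\iota_{xz}$ have the same image and differ by a unit. These units form a $2$-cocycle on the nerve of the poset of cells. It is a coboundary by Lemma \ref{lem:nerve}, so we can rescale the $\iota_{xy}$ to obtain a model. In the same way, uniqueness follows from the vanishing of $H^1$, and the last assertion from connectedness.
\end{proof}

Fix a model. Let $\tL$ be the group of pairs $(g,T)$, where $g\in L$ and $T$ is a family of isomorphisms $T_x:\eta_x\to\eta_{gx}$ which intertwine $g:\Gamma_x\to\Gamma_{gx}$ and commute with the $\iota_{xy}$. By Lemma \ref{lem:model}, we have a central extension
\[1\to R_0^\times\to\tL\to L\to1.\]

\subsection{The system attached to $\theta$}
From now on $\Gamma_x$ is the pushout of $J^1_x$ along $\theta_x:H^1_x\to\mu$. By Proposition \ref{prop:var}(i), $\Gamma_{xy}$ is generated by $\mu$ and the image of $J^1_x\cap J^1_y$. We let $\mathrm p_{xy}$ be induced by the inclusion $J^1_x\cap J^1_y\subseteq J^1_y$; it is well defined by \ref{S2}. With $L$ acting by conjugation, this is a Heisenberg system. In a model, $\eta_x$ is the Heisenberg representation of $J^1_x$ over $R_0$, and
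\[\iota_{xy}(\eta_y)=e(H^1_y\cap J^1_x,\theta_y)\,\eta_x.\]

\begin{lemma}\label{lem:s}
There is a map $s:L^+\to\tL$ such that, whenever $u\in L_x^+$, the element $s(u)$ is the lift of $u$ which acts on $\eta_x$ by the scalar $\theta_x(u)$. It is multiplicative on each $L_x^+$, and $\tilde g\,s(u)\,\tilde g^{-1}=s(gug^{-1})$ for any lift $\tilde g$ of $g\in L$.
\end{lemma}

\begin{proof}
An element $u\in L_x^+\subseteq H^1_x$ acts trivially on $\Gamma_x$. So it has a unique lift $s_x(u)$ acting on $\eta_x$ by $\theta_x(u)$. If $x\preceq y$ then $s_x(u)=s_y(u)$, because lifts commute with $\iota_{xy}$ and $\theta_x(u)=\theta_y(u)$. In general, if $u\in L_x^+\cap L_y^+$ then $u\in L_z^+$ for all $z\in[x,y]$, and passing from cell to cell along the segment gives $s_x(u)=s_y(u)$. The remaining assertions follow from \ref{S2}.
\end{proof}

\subsection{Levi subgroups}
Let $M$ be a $\beta$-Levi subgroup and $P=MU$. For $x\in\cB_M$, let $\Gamma^M_x\subseteq\Gamma_x$ be the pushout of $J^1_x\cap M$. These groups form a Heisenberg system for $M\cap L$, indexed by the cells contained in $\cB_M$.

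\begin{proposition}\label{prop:levi}
Let $(\eta_x,\iota_{xy})$ be a model. The coinvariants $\eta_x^M=(\eta_x)_{J^1_x\cap U}$, for $x\in\cB_M$, form a model of $(\Gamma^M_x)$, with transition maps $\bar\iota_{xy}$ induced by the $\iota_{xy}$.
\end{proposition}

\begin{proof}
The decomposition $\fg=\bar{\mathfrak u}\oplus\mathfrak m\oplus\mathfrak u$ induces decompositions of $W$, $\cH_x$ and $\cJ_x$. The two outer components of $W_x$ are isotropic, in duality with each other, and orthogonal to the middle one. By \ref{S5}, the images $\bar Y_x$ and $Y_x$ of $J^1_x\cap\bar U$ and $J^1_x\cap U$ in $\Gamma_x$ map isomorphically onto them. Hence $\eta_x^{\bar Y_x}$ is a Heisenberg module for $\Gamma^M_x$, and $\eta_x$ is the direct sum of its translates by $Y_x$. So the projection $\eta_x^{\bar Y_x}\to\eta^M_x$ is bijective.

Let $x\preceq y$. The map $\mathrm p_{xy}$ sends $Y_x\cap\Gamma_{xy}$ into $Y_y$, and similarly for $\bar Y$. Since $Y_y$ and $\bar Y_y$ inject into $W_y$, these maps are onto, and
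\[K_{xy}=\bar K\times K^M\times K^U,\qquad\text{with }\bar K\subseteq\bar Y_x,\quad K^M\subseteq\Gamma^M_x,\quad K^U\subseteq Y_x.\]
Therefore $\iota_{xy}$ induces a map $\bar\iota_{xy}:\eta^M_y\to(\eta_x^M)^{K^M}$. If $v\in\eta_x^{\bar Y_x}$ is fixed by $K^M$, then $e(K^U)v$ lies in $\eta_x^{K_{xy}}=\iota_{xy}(\eta_y)$ and has the same image in $\eta^M_x$ as $v$. So $\bar\iota_{xy}$ is a surjection between Heisenberg modules for $\Gamma_y^M$, and is bijective. Transitivity is inherited from the $\iota_{xy}$.
\end{proof}

A lift of $g\in M\cap L$ to $\tL$ acts on these coinvariants. So the restriction of $\tL$ to $M\cap L$ is the extension attached to $(\Gamma_x^M)$.

\begin{lemma}\label{lem:commute}
If $L_i$ is a linear factor of $L$, the lifts to $\tL$ of elements of $L_i$ commute with the lifts of elements of the other factors.
\end{lemma}

\begin{proof}
Take $M=M_1\times M_2\supseteq L$ with $M_1=\mathrm{GL}_D(V_i)$. Then $\cB_M=\cB=\cB_1\times\cB_2$, where $\cB_a$ is the building of $M_a\cap L$. By \ref{S5}, $\Gamma^M_x$ is the central product of the pushouts of $J^1_x\cap M_1$ and $J^1_x\cap M_2$. By Lemma \ref{lem:apt} and \ref{S2}, the $a$-th of these depends only on the component $x_a\in\cB_a$, and they form a Heisenberg system on the cells of $\cB_a$, defined with the same $N$. The tensor product of models of these two systems is a model of $(\Gamma^M_x)$. On it, an element of $M_a\cap L$ has a lift acting only on the $a$-th factor, and such lifts commute. Now use Lemma \ref{lem:model}.
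\end{proof}

\section{Splitting the central extension}\label{s:split}

We call a model \emph{equivariant} if it is given with a splitting $g\mapsto(g,\kappa(g))$ of $\tL$ which extends $s$. Thus $L$ acts on the model, and $u\in L_x^+$ acts on $\eta_x$ by $\theta_x(u)$.

\begin{theorem}\label{thm:split}
The Heisenberg system attached to $\theta$ has an equivariant model.
\end{theorem}

Two such splittings differ by a character of $L$ trivial on $L^+$.

\subsection{The prime-to-$p$ part}
Put $Q=R_0^\times/\mu$. This group has no $p$-torsion. We shall use the following consequence of Lemma \ref{lem:nerve}. Suppose we are given a $Q$-torsor for each cell, and transitive isomorphisms between the torsors of comparable cells. Then the compatible families of elements form a $Q$-torsor.

\begin{proposition}\label{prop:delta}
There is a homomorphism $\delta:\tL\to Q$ which extends the projection $R_0^\times\to Q$ and is trivial on $s(L^+)$.
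\end{proposition}

\begin{proof}
\emph{Suppose first that $p$ is odd.} Let $\cS_W$ be the Heisenberg representation over $R_0$ of the group $\Heis(W)=W\times\mu$, as in Appendix \ref{app}. The groups $\Gamma'_x=(\cJ_x\times\mu)/\cH_x$ form a second Heisenberg system. The modules $\eta'_x=\cS_W^{\cH_x}$, with the inclusions, are a model of it. By Proposition \ref{prop:weil}, $L$ acts smoothly on $\cS_W$, and hence on this model, by operators $\kappa'(g)$.

Let $\mathcal I_x$ be the set of $R_0$-linear isomorphisms $f:\eta_x\to\eta'_x$ which intertwine some isomorphism $\Gamma_x\to\Gamma'_x$ of extensions of $W_x$ by $\mu$. Such isomorphisms of extensions exist, because $\mu$ is divisible and the commutator pairings agree. Any two differ by a character of $W_x$, that is, by an inner automorphism. Hence $\mathcal I_x/\Gamma_x$ is a $Q$-torsor.

Let $x\preceq y$. Every character of $\cH_y/\cH_x$ extends to $W_x$, so each class in $\mathcal I_x/\Gamma_x$ contains an $f$ carrying $K_{xy}$ to $K'_{xy}$. This $f$ is unique up to $\Gamma_{xy}$, and it restricts to an element of $\mathcal I_y$. We obtain isomorphisms of torsors $\mathcal I_x/\Gamma_x\to\mathcal I_y/\Gamma_y$. They are transitive: for $x\preceq y\preceq z$, an $f$ carrying $K_{xz}$ to $K'_{xz}$ also carries $K_{xy}$ to $K'_{xy}$.

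An element $(g,T)\in\tL$ acts on the torsor of compatible families by $f\mapsto\kappa'(g)fT^{-1}$. This action commutes with $Q$, so it is translation by $\delta(g,T)^{-1}$ for a homomorphism $\delta$, and $\delta$ extends the projection. An open subgroup of $L_x^+$ acts trivially on $\eta'_x$ and, through $s$, on $\eta_x$. So $\delta(s(L_x^+))$ is a finite $p$-subgroup of $Q$, and is trivial.

\emph{Now suppose that $p=2$}, so that $h=0$ and $-1\in\mu$. The ranks $d_x$ of the $\eta_x$ are powers of $2$. They are bounded, since $\mathfrak p_F\fJ_x\subseteq\fH_x$; let $d$ be the largest. Let $\mathcal D_x$ be the $Q$-torsor of generators of $(\det\eta_x)^{\otimes d/d_x}$ modulo $\mu$. The group $\Gamma_x$ acts on $\det\eta_x$ through $\mu$. So, for $x\preceq y$, the decomposition \eqref{eq:ind} gives an isomorphism $\det\eta_x\simeq(\det\eta_y)^{\otimes d_x/d_y}$ which is well defined up to $\mu$. This yields transitive isomorphisms $\mathcal D_x\simeq\mathcal D_y$. The action of $\tL$ on compatible families is a homomorphism $\delta_0:\tL\to Q$. It is trivial on $s(L^+)$ and sends $a\in R_0^\times$ to $a^d$.

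The induced map $L\to Q/Q^d$ takes values in a $2$-group and kills a Sylow pro-$2$ subgroup of each parahoric subgroup. So it factors through $L/L^0\simeq\ZZ^I$, and lifts to a homomorphism $\xi:L/L^0\to Q$. Then $\delta_0\xi^{-1}$ takes values in $Q^d$, and we let $\delta$ be its unique $d$-th root.
\end{proof}

\subsection{The $p$-part}
\begin{proof}[Proof of Theorem \ref{thm:split}]
The kernel $\widehat L$ of $\delta$ is a central extension of $L$ by $\mu$ containing $s(L^+)$. It suffices to split $\widehat L$ compatibly with $s$. We write $\widehat K$ for the inverse image in $\widehat L$ of a subgroup $K$ of $L$.

Let $K$ be a parahoric subgroup, with Sylow pro-$p$ subgroup $S=L_y^+$ of index $m$. Then $\widehat S=\mu\times s(S)$; let $\lambda:\widehat S\to\mu$ be the projection. Composing $\lambda$ with the transfer gives a homomorphism $\widehat K\to\mu$, equal to $a\mapsto a^m$ on $\mu$. For $u\in K\cap L^+$, its value at $s(u)$ is a product of terms $\lambda(\tilde t^{-1}s(u)^n\tilde t)$ with $t^{-1}u^nt\in S$. These terms are trivial by Lemma \ref{lem:s}. As $m$ is prime to $p$, we may take an $m$-th root, and we get a retraction $\widehat K\to\mu$ killing $s(K\cap L^+)$. Its kernel gives a splitting $s_K:K\to\widehat K$ which agrees with $s$ on $K\cap L^+$.

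This splitting is unique, because a homomorphism $K\to\mu$ trivial on $S$ is trivial. So the $s_K$ are compatible with inclusions and with conjugation by $\widehat L$. As $L^0$ is an amalgam, they extend to a splitting $s^0:L^0\to\widehat L$. The image of $s^0$ is generated by all the $s_K(K)$, so it is normal in $\widehat L$.

The quotient $\widehat L/s^0(L^0)$ is a central extension of $\prod\Omega_i$ by $\mu$. We claim that its commutator pairing is trivial. It is trivial on each cyclic group $\Omega_i$. It is trivial when one argument lies in a finite $\Omega_i$, because then $|\Omega_i|\le2$ and $p$ is odd. Of two distinct infinite factors at least one is linear, and Lemma \ref{lem:commute} applies. So the quotient is abelian. Since $\mu$ is divisible, the quotient retracts onto $\mu$. The kernel of the resulting retraction $\widehat L\to\mu$ gives a splitting which extends $s^0$, and hence $s$.
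\end{proof}

We fix an equivariant model for the rest of the paper. The actions of $L_x$ and $J^1_x$ on $\eta_x$ agree on $L_x\cap J^1_x=L_x^+$. They therefore define a representation $\kappa_x$ of $J_x=L_xJ^1_x$ extending $\eta_x$, and conjugation by $b\in L$ carries $\kappa_x$ to $\kappa_{bx}$.

\section{Reduction to depth zero}\label{s:equiv}

An $R$-representation is an $R_0$-representation with a commuting action of $R$. All our functors are $R_0$-linear, so we may construct them over $R_0$.

\subsection{The functor}
For a smooth representation $\pi$ of $G$, put
\[\cV_x=\cV_x(\pi)=\Hom_{J^1_x}(\eta_x,\pi).\]
An element $g\in L$ maps $\cV_x$ to $\cV_{gx}$ by $g\cdot f=\pi(g)\circ f\circ\kappa(g)^{-1}$. The group $L_x^+$ acts trivially on $\cV_x$.

Let $x\preceq y$. By \eqref{eq:ind}, the map $f\mapsto f\circ\iota_{xy}$ is a bijection $\cV_x\to\Hom_{J^1_x\cap J^1_y}(\eta_y,\pi)$. It carries the action of $u\in L_y^+$ to composition with $\theta_y(u)^{-1}\pi(u)$. Since $J^1_y=L_y^+(J^1_x\cap J^1_y)$, we obtain an isomorphism
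\[\phi_{xy}:\cV_y\xrightarrow{\ \sim\ }\cV_x^{L_y^+},\qquad\text{characterized by }\phi_{xy}(f)\circ\iota_{xy}=f.\]
These maps are transitive and $L$-equivariant.

We now pass from cells to facets. If $x\preceq y$ lie in one facet $\sigma$, then $\phi_{xy}$ maps onto $\cV_x$. By Lemma \ref{lem:nerve}, these maps identify all the $\cV_x$, for $x\in\sigma$, with a single module $\cV_\sigma$. If $\sigma\subseteq\overline{\sigma'}$, define $\cV_{\sigma'}\to\cV_\sigma$ to be $\phi_{xy}$, for $x\in\sigma$ and $y\in\sigma'\cap\St(x)$. This does not depend on $y$, because $\sigma'\cap\St(x)$ is a non-empty convex union of cells. It does not depend on $x$, because for $x\preceq x'$ in $\sigma$ we may use one $y\in\St(x')$ for both. Choosing points $x\preceq y\preceq z$ shows that the maps are transitive.

We have constructed an equivariant coefficient system of depth zero. By Theorem \ref{thm:Lanard} there is a functor $\Phi:\Rep_R(G)\to\Rep_R(L)_0$ with natural $L$-equivariant identifications
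\[\Phi(\pi)^{L_x^+}=\cV_x(\pi),\]
under which the $\phi_{xy}$ become inclusions. It is exact, commutes with direct sums, and kills the endo-factors other than $\Rep_R(\ft)$.

\begin{lemma}\label{lem:key}
Let $x,y\in\cB$ and $f\in\cV_x$, and put $f'=e(L_y^+)f\in\cV_y$, computed in $\Phi(\pi)$. Then the images of $f$ and $f'$ in $\pi$ satisfy
\[\im f'=R_0[J^1_y]\,e_y\,\im f.\]
\end{lemma}

\begin{proof}
If $y\preceq x$ then $f'=\phi_{yx}(f)$. Its image is generated under $J^1_y$ by $\im f$, on which $e_y$ is the identity. If $x\preceq y$ then
\begin{equation}\label{eq:proj}
f'=e(L_y^+,\theta_y)\circ f\circ\iota_{xy}.
\end{equation}
Its image is $e(L_y^+,\theta_y)\,e(H^1_y\cap J^1_x,\theta_y)\im f$, which is $e_y\im f$ by Proposition \ref{prop:var}(i).

In general we use induction on the number of cells meeting $[x,y]$. Choose $z\in[x,y]$ in the cell just before that of $y$. By Proposition \ref{prop:var}(ii) we have $f'=e(L_y^+)e(L_z^+)f$, so
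\[\im f'=R_0[J^1_y]\,e_y\,R_0[J^1_z]\,e_z\im f.\]
Now $J^1_z=(J^1_z\cap J^1_y)(J^1_z\cap J^1_x)$. The first factor commutes with $e_y$. The second commutes with $e_z$ and preserves $\im f$. Hence $\im f'=R_0[J^1_y]e_ye_ze_x\im f$, and $e_ye_ze_x=e_ye_x$.
\end{proof}

\subsection{The equivalence}
\begin{theorem}\label{thm:equiv}
The functor $\Phi$ restricts to an equivalence $\Rep_R(\ft)\to\Rep_R(L)_0$. For $x\in\cB$ and an $R[L_x/L_x^+]$-module $\rho$, we have
\[\Phi(\ind_{J_x}^G(\kappa_x\otimes\rho))\simeq\ind_{L_x}^L\rho.\]
For $b\in L$, the resulting isomorphism of Hecke algebras matches the functions supported on $J_xbJ_x$ with those supported on $L_xbL_x$.
\end{theorem}

\begin{proof}
For the first assertion we may take $R=R_0$. Put $\Pi_x=\ind_{J^1_x}^G\eta_x=R_0[G]\otimes_{R_0[J^1_x]}\eta_x$. By \ref{S6} and \eqref{eq:Morita}, the $\Pi_x$ are finitely generated projective generators of $\Rep_{R_0}(\ft)$. The inclusion $v_x:\eta_x\to\Pi_x$ is an element of $\Phi(\Pi_x)^{L_x^+}$, so it defines a map
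\[\epsilon_x:\ind_{L_x^+}^LR_0\to\Phi(\Pi_x).\]
We claim that $\epsilon_x$ is bijective. Both sides have depth zero, so it suffices to check this on $L_y^+$-invariants for each $y$.

On the left, the invariants have a basis indexed by $b\in L_y^+\backslash L/L_x^+$, and $\epsilon_x$ sends the $b$-th basis vector to $f_b=e(L_y^+)\,b\cdot v_x$. For $g\in G$, let $\Pi_x[g]=R_0[J^1_y]\,g\eta_x$ be the summand of $\Pi_x$ supported on $J^1_ygJ^1_x$. By \ref{S4}, $e_y\Pi_x[g]=0$ unless $g\in J^1_yLJ^1_x$, and the invariants on the right are
\[\cV_y(\Pi_x)=\bigoplus_{b\in L_y^+\backslash L/L_x^+}\mathcal M_b,\qquad\mathcal M_b=\Hom_{J^1_y}(\eta_y,\Pi_x[b]).\]
Lemma \ref{lem:key}, applied to $b\cdot v_x\in\cV_{bx}$, gives $\im f_b=R_0[J^1_y]e_yb\eta_x=e_y\Pi_x[b]$. So $f_b\in\mathcal M_b$, and by \eqref{eq:Morita} it generates $\mathcal M_b$.

The module $\mathcal M_b$ is torsion-free. It is also non-zero. Indeed, over $\mathbb C$ the representation of $J^1_{bx}$ induced from $\theta_{bx}$ is a multiple of $b\eta_x$, and by \ref{S2} it contains the restriction of $\theta_y$ to $H^1_y\cap J^1_{bx}$. Hence $e_yb\eta_x\ne0$. So $f_b$ is a basis of $\mathcal M_b$, which proves the claim.

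It follows that $\Phi$ induces a bijection
\[\Hom_G(\Pi_x,\pi)=\Phi(\pi)^{L_x^+}=\Hom_L(\Phi(\Pi_x),\Phi(\pi))\]
for every $\pi$. Every object of $\Rep_{R_0}(\ft)$ has a presentation by direct sums of the $\Pi_x$, and every object of $\Rep_{R_0}(L)_0$ has one by direct sums of the $\Phi(\Pi_x)$. Since $\Phi$ is exact and commutes with direct sums, it is an equivalence.

Now let $R$ be arbitrary and $\pi=\ind_{J_x}^G(\kappa_x\otimes\rho)$. For $\pi'\in\Rep_R(\ft)$,
\[\Hom_G(\pi,\pi')=\Hom_{L_x}(\rho,\cV_x(\pi'))=\Hom_L(\ind_{L_x}^L\rho,\Phi(\pi')).\]
So the natural map $\rho\to\cV_x(\pi)$ extends to an isomorphism $\ind_{L_x}^L\rho\simeq\Phi(\pi)$. By Lemma \ref{lem:key}, it sends the $L_x^+$-fixed vectors supported on $L_xbL_x$ to maps whose image is supported on $J_xbJ_x$. By \ref{S4} we have $J_xbJ_x\cap L=L_xbL_x$, so the two decompositions by double cosets correspond.
\end{proof}

\subsection{Resolutions}\label{ss:res}
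The building $\cB$ is the product of the reduced building and an affine space $X$, on which $L$ acts through a lattice of translations of full rank. Decompose $X$ into the translates of a fundamental parallelepiped and their faces. A \emph{tile} is the product of one of these with a facet of the reduced building. There are finitely many $L$-orbits of tiles. The stabilizer $L_c$ of a tile $c$ is the stabilizer of its barycentre. It acts on the orientations of $c$ by a character $\mathrm{or}_c$ of $L_c/L_c^+=J_c/J^1_c$.

\begin{theorem}\label{thm:res}
For $\pi\in\Rep_R(\ft)$ there is a functorial exact sequence
\[0\to C_n(\pi)\to\dots\to C_0(\pi)\to\pi\to0\]
with terms as in Theorem \ref{B}. The last map is induced by the inclusions $\pi^{\theta_c}\subseteq\pi$.
\end{theorem}

\begin{proof}
Tensor the resolution of $\Phi(\pi)$ in Theorem \ref{thm:Lanard} with the cellular chain complex of $X$, which is a resolution of $\ZZ$ by free abelian groups. We obtain a resolution of $\Phi(\pi)$ with terms $\bigoplus_c\ind_{L_c}^L(\cV_c\otimes\mathrm{or}_c)$. By \eqref{eq:Morita} we have $\kappa_c\otimes\cV_c\simeq\pi^{\theta_c}$. So Theorem \ref{thm:equiv} carries this resolution to the required one.
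\end{proof}

\subsection{Beta extensions}
We recall the definition from \cite[\S6.1]{HKSS}. Let $x$ be a vertex, and $y$ a rational point of a chamber with $\fa_{y,0}\subseteq\fa_{x,0}$. There is a unique extension of $\eta_x$ to $L_y^+J^1_x$ which induces the same representation of $G\cap(1+\fa_{y,0+})$ as $\eta_y$ does. A \emph{beta extension} is an extension of this representation to $J_x$. The notion does not depend on $y$.

\begin{theorem}\label{thm:beta}
Let $R$ be an algebraically closed field, and extend scalars to $R$.
\begin{enumerate}[(i)]
\item If $x$ is a vertex then $\kappa_x$ is a beta extension.
\item For all $x,y\in\cB$, every element of $L$ intertwines $\kappa_x$ with $\kappa_y$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Choose a rational point $y$ of a chamber with $x\preceq y$. The map $\iota_{xy}$ is equivariant for $L_y^+$ and for $J^1_x\cap J^1_y$, hence for $J^1_y$. By \eqref{eq:ind}, the restriction of $\kappa_x$ to $L_y^+J^1_x$ is induced from the representation $\eta_y$ of $J^1_y$. Now use transitivity of induction.

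(ii) By equivariance it suffices to treat the element $1$. We work over $R_0$, with the notation of the proof of Theorem \ref{thm:equiv}. Let $\mathrm{pr}:\Pi_x\to\eta_x$ be the projection onto the summand supported on $J^1_x$, and put $t=\mathrm{pr}\circ f_1$. By Frobenius reciprocity, $t$ is a basis of $\Hom_{J^1_x\cap J^1_y}(\eta_y,\eta_x)$. This is a direct summand of $\Hom_{R_0}(\eta_y,\eta_x)$, so $t$ remains non-zero over $R$.

Let $g\in L_x\cap L_y$. Define a $G$-automorphism $a_g$ of $\Pi_x$ by $a_g(k\otimes v)=kg^{-1}\otimes\kappa(g)v$. The operator $\Phi(a_g)\circ g$ on $\Phi(\Pi_x)$ fixes $v_x$ and commutes with $e(L_y^+)$, so it fixes $f_1$. That is, $a_g\circ g\circ f_1\circ\kappa(g)^{-1}=f_1$. Since $\mathrm{pr}\circ a_g\circ g=\kappa(g)\circ\mathrm{pr}$, we get $\kappa(g)t=t\kappa(g)$.

It remains to see that $J_x\cap J_y=(L_x\cap L_y)(J^1_x\cap J^1_y)$. Suppose $bj=b'j'$ with $b\in L_x$, $j\in J^1_x$, $b'\in L_y$ and $j'\in J^1_y$. By \ref{S4}, $b'^{-1}b\in L_y^+L_x^+$. After changing $b$ and $b'$ by elements of $L_x^+$ and $L_y^+$, we therefore have $b=b'$ and $j=j'$.
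\end{proof}

\section{Parabolic induction and restriction}\label{s:par}

Let $M$ be a $\beta$-Levi subgroup and $P=MU$. By Proposition \ref{prop:levi}, the coinvariants $\eta^M_x$ form an equivariant model for $M\cap L$ on the cells of $\cB_M$. The facts \ref{S4} and \ref{S6} hold for $M$ factor by factor, and Proposition \ref{prop:var} holds after intersecting with $M$, with the same proof. So Section \ref{s:equiv} applies to this model. It gives modules $\cV^M_x(\tau)=\Hom_{J^1_x\cap M}(\eta^M_x,\tau)$ and a functor $\Phi_M$, which restricts to an equivalence $\Rep_R(\ft_M)\to\Rep_R(M\cap L)_0$.

\begin{theorem}\label{thm:par}
There are natural isomorphisms $\Phi_M(\pi_U)\simeq\Phi(\pi)_{U\cap L}$ for $\pi\in\Rep_R(G)$, and $\Phi(i_P^G\tau)\simeq i_{P\cap L}^L\Phi_M(\tau)$ for $\tau\in\Rep_R(\ft_M)$.
\end{theorem}

\begin{proof}
For $x\in\cB_M$, passing to coinvariants defines a map
\[q_x:\cV_x(\pi)\to\cV^M_x(\pi_U)\subseteq\Phi_M(\pi_U).\]
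These maps are $(M\cap L)$-equivariant. They are compatible with the $\phi_{xy}$, by the characterization of the latter.

Choose an element $\zeta\in L$ of the split centre of $M$ which strictly expands $U$ and contracts $\bar U$. It acts on $\cB_M$ by a translation. Let $(x_t)_{t\ge0}$ be the ray with $x_n=\zeta^nx$. Let $K$ be one of $L^+$, $H^1$, $J^1$. By Lemma \ref{lem:apt}, as $t$ grows, $K_{x_t}\cap M$ is constant and $K_{x_t}\cap\bar U$ decreases to $1$. The group $K_{x_t}\cap U$ increases and exhausts $U$, or $U\cap L$ when $K=L^+$.

The modules $\cV_{x_t}(\pi)=\Phi(\pi)^{L_{x_t}^+}$ form a direct system under the maps $e(L^+_{x_t})$, which act on the earlier terms as $e(L^+_{x_t}\cap U)$. By Jacquet's standard argument, the limit is the module of $(L_x^+\cap M)$-invariants in $\Phi(\pi)_{U\cap L}$. We show that the $q_{x_t}$ identify this limit with $\cV_x^M(\pi_U)$.

\emph{The $q_{x_t}$ are compatible with the direct system.} It suffices to consider consecutive cells $y,y'$ of the ray, with $y'$ the later one. Let $f\in\cV_y$ and $f'=e(L^+_{y'})f$. If $y'\preceq y$ then $f'=\phi_{y'y}(f)$, a case already treated. If $y\preceq y'$ then $L^+_{y'}=(L^+_{y'}\cap U)L_y^+$, so \eqref{eq:proj} and \ref{S5} give $f'=e(L^+_{y'}\cap U)\circ f\circ\iota_{yy'}$. Hence $q_{y'}(f')=q_y(f)\circ\bar\iota_{yy'}$. This says that $q_{y'}(f')=q_y(f)$ in $\Phi_M(\pi_U)$.

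\emph{Injectivity.} Suppose $q_y(f)=0$, for a point $y$ of the ray. Then the finitely generated $R_0$-module $\im f$ dies in $\pi_U$. So it is killed by $e(H^1_{x_t}\cap U)$, and hence by $e_{x_t}$, for large $t$. By Lemma \ref{lem:key}, $e(L^+_{x_t})f=0$.

\emph{Surjectivity.} Along the ray the maps $\bar\iota$ are isomorphisms, and they identify all the $\eta^M_{x_t}$. Lift a given element of $\cV^M_x(\pi_U)$ to a $(J^1_x\cap M)$-homomorphism $f_0:\eta^M_x\to\pi$. By \eqref{eq:HJ}, for $t$ outside a discrete set we have $J^1_{x_t}=(J^1_x\cap M)H^1_{x_t}$, and then $\eta_{x_t}=\eta^M_{x_t}$. Take such a $t$, large enough that $H^1_{x_t}\cap\bar U$ fixes $\im f_0$. Then $e_{x_t}\circ f_0=e(H^1_{x_t}\cap U)\circ f_0$ lies in $\cV_{x_t}(\pi)$ and maps to the given element.

The resulting isomorphisms are $(M\cap L)$-equivariant. They are compatible with the inclusions attached to $x\preceq y$, because $\zeta^nx\preceq\zeta^ny$. So $\Phi(\pi)_{U\cap L}$ and $\Phi_M(\pi_U)$ have isomorphic coefficient systems on $\cB_M$. The former has depth zero because $\cB=(U\cap L)\cB_M$. Theorem \ref{thm:Lanard} now gives the first isomorphism.

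Finally, for $\pi\in\Rep_R(\ft)$ and $\tau\in\Rep_R(\ft_M)$, Frobenius reciprocity and \ref{S6} give
\begin{align*}
\Hom_L(\Phi(\pi),\Phi(i_P^G\tau))&=\Hom_M(\pi_U,\tau)=\Hom_{M\cap L}(\Phi_M(\pi_U),\Phi_M(\tau))\\
&=\Hom_L(\Phi(\pi),i^L_{P\cap L}\Phi_M(\tau)).
\end{align*}
Parabolic induction preserves depth zero, so Yoneda's lemma gives the second isomorphism.
\end{proof}

\appendix
\section{The Weil representation of the centralizer}\label{app}

In this appendix $p$ is odd. For a symplectic space $(W,\omega)$ over $F_\circ$, let $\Heis(W)=W\times\mu$, with product
\[(w,a)(w',a')=(w+w',aa'\psi(\tfrac12\omega(w,w'))).\]
Let $\cS_W$ be the $R_0$-representation compactly induced from $\mathcal N\times\mu$, where $\mathcal N$ is a lattice equal to its own orthogonal, $\mathcal N$ acts trivially and $\mu$ acts by scalars. We use three standard properties of these lattice models; see \cite[Chapitre 2]{MVW} for complex coefficients. They hold over $R_0$ because they involve only Fourier inversion on finite $p$-groups.
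\begin{itemize}
\item Up to isomorphism $\cS_W$ does not depend on $\mathcal N$. If $\cH\subseteq\cH^\perp$ is a lattice, then $\cS_W^{\cH}$ is a Heisenberg module for $(\cH^\perp\times\mu)/\cH$.
\item For an orthogonal sum, $\cS_{W\oplus W'}\simeq\cS_W\otimes\cS_{W'}$.
\item If $Y$ is an isotropic subspace, then $\cS_W\simeq\ind_{Y^\perp\times\mu}^{\Heis(W)}\cS_{Y^\perp/Y}$.
\end{itemize}

Suppose a topological group acts continuously on $(W,\omega)$. We say the action \emph{lifts} if there is a smooth $R_0$-linear action on $\cS_W$ compatible with the action on $\Heis(W)$. By the properties above, an orthogonal sum of actions which lift also lifts. If $Y$ is stable and isotropic and the action on $Y^\perp/Y$ lifts, then so does the action on $W$.

\begin{lemma}\label{lem:kudla}
Let $K/K_\circ$ be a quadratic extension of finite extensions of $F_\circ$. Suppose that $W$ is a $K$-vector space, and that the adjoint of each $a\in K$ with respect to $\omega$ is its conjugate. Then the action of the group $\mathrm U(W)$ of $K$-linear isometries lifts.
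\end{lemma}

\begin{proof}
Write $\omega=\lambda\circ\operatorname{tr}_{K/K_\circ}\circ\,\omega_K$, with $\omega_K$ skew-hermitian and $\lambda:K_\circ\to F_\circ$ a non-zero linear form. Replacing $\psi$ by $\psi\circ\lambda$, we may assume $K_\circ=F_\circ$. Let $W^-$ be $W$ with the opposite form. The invariants in $\cS_{W\oplus W^-}$ of a self-dual lattice of $W^-$ form $\cS_W$, and they are preserved by any lift of $\mathrm U(W)\times1$. So it suffices to treat $W\oplus W^-$. Its isometry group is $\mathrm U(n,n)$, and we may take $\cS_{W\oplus W^-}=C_c^\infty(K^n,R_0)$.

Let $\chi$ be a character of $K^\times$ extending the quadratic character $\epsilon$ of $K_\circ^\times$ attached to $K$. By Kudla \cite[Theorem 3.1 and \S5]{Kudla}, there is a smooth lift of the action to $C_c^\infty(K^n,\mathbb C)$ with the following properties. The unipotent radical of the Siegel parabolic subgroup acts by multiplication by $\mu$-valued functions. The long Weyl element acts by a multiple of a Fourier transform. An element $a$ of the Levi factor $\mathrm{GL}_n(K)$ acts by
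\[f(v)\mapsto\chi(\det a)\,|\det a|_K^{1/2}f(va).\]
Hence the unipotent radical and its opposite both preserve $C_c^\infty(K^n,R_0)$. Together with the Levi factor they generate the group. So it suffices to choose $\chi$ such that $\chi|\cdot|_K^{1/2}$ takes values in $R_0^\times$.

Let $q$ be the cardinality of the residue field of $K_\circ$. If $K/K_\circ$ is unramified, take $\chi$ unramified and quadratic; then $|\cdot|_K^{1/2}$ takes values in $q^{\ZZ}$. Otherwise, choose a uniformizer $\varpi$ of $K$ with $\bar\varpi=-\varpi$. Let $\chi$ be the quadratic residue character on units, and let $\chi(\varpi)^2=\epsilon(-1)$. This extends $\epsilon$, because $-\varpi^2$ is a norm. Then $q\chi(\varpi)|\varpi|_K^{1/2}$ is a square root of $\epsilon(-1)q$. Up to sign it is a quadratic Gauss sum, which is a unit of $R_0$.
\end{proof}

\begin{proposition}\label{prop:weil}
The action of $L$ on $W=\fg/(\fg\cap B)$ lifts.
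\end{proposition}

\begin{proof}
The operator $c:X\mapsto\beta X-X\beta$ acts on $W$, commutes with $L$, and satisfies $\omega(cX,Y)=-\omega(X,cY)$. So $W$ is the orthogonal sum of two $L$-stable subspaces $W_{\mathrm{inv}}$ and $W_{\mathrm{nil}}$, on which $c$ is invertible and nilpotent respectively.

Consider $W_{\mathrm{inv}}$. Passing repeatedly to $Y^\perp/Y$, we may assume that no non-zero isotropic subspace is stable under both $L$ and $c$. Then $W_{\mathrm{inv}}$ is an orthogonal sum of minimal stable subspaces. On each of them $c$ generates a field, by Schur's lemma, and the adjoint involution $c\mapsto-c$ of this field is non-trivial. So Lemma \ref{lem:kudla} applies.

It remains to find an $L$-stable Lagrangian subspace of $W_{\mathrm{nil}}$. (This space is zero when $E/F$ is separable.) Over an algebraic closure $\bar F$, the algebra $A$ becomes a matrix algebra. The Jordan blocks of $\beta$ for a given eigenvalue $\lambda$ all have one size $m$, the inseparable degree of the corresponding $E_i/F$. The endomorphisms of the generalized $\lambda$-eigenspace form a free module over
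\[\bar F[t_1,t_2]/(t_1^m,t_2^m)=\bar F[t_1,c]/(t_1^m,c^m),\]
where $t_1,t_2$ are left and right multiplication by $\beta-\lambda$, and $c=t_1-t_2$. The equality holds because $m$ is $1$ or a power of the characteristic of $F$. On the homomorphisms between distinct generalized eigenspaces, $c$ is invertible. So all nilpotent Jordan blocks of $c$ on $A$ have odd size, and the same holds on its direct summand $\fg$.

Since $W=\fg/\ker c$, all Jordan blocks of $c$ on $W_{\mathrm{nil}}$ have even size. Therefore the $L$-stable subspace
\[Y=\sum_{j\geq1}(\ker c^j\cap\im c^j)\subseteq W_{\mathrm{nil}}\]
has half the dimension of $W_{\mathrm{nil}}$. It is isotropic, because $(\ker c^j)^\perp=\im c^j\supseteq\im c^l$ for $l\ge j$.
\end{proof}

\end{document}
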